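\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\cN}{\mathcal N}
\newcommand{\N}{\mathrm N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bx}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Tr}{Tr}

\title{The Hasse principle for almost all intersections\\
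of two quadrics in $\bbP^4$ and $\bbP^5$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over any number field and for every $n\geqslant 4$, we prove the Hasse
principle and weak approximation for all but a proportion $O(A^{-\delta})$ of
the intersections of two quadrics in $\bbP^n$ with coefficients of size at most
$A$. This includes del Pezzo surfaces of degree $4$. We also show that the
smallest solution typically has order of magnitude $A^{2/(n-3)}$. The proof is
unconditional. It uses the second moment method of Browning, Le Boudec and
Sawin \cite{BLS}, with a new estimate for the lattice of quadrics through two
points.
\end{abstract}

\section*{Introduction}

Let $k$ be a number field and let $X\subset\bbP^n_k$ be a geometrically
integral complete intersection of two quadrics which is not a cone. For
$n\geqslant4$ one expects the Brauer--Manin obstruction to explain every failure
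of the Hasse principle on a smooth proper model of $X$. If $X$ is smooth, this
obstruction is empty for $n\geqslant5$, and it is empty for sufficiently general
$X$ when $n=4$.

The Hasse principle for smooth proper models was proved for $n\geqslant8$ by
Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS}. For $n=7$ it is due
to Heath-Brown \cite{HB} in the smooth case (see also \cite{CT}) and to Molyakov
\cite{Mo} in general. Wei \cite{We} has recently settled $n=6$, and has proved
the conjecture for singular $X$ in $\bbP^5$. There remain the smooth
intersections in $\bbP^5$ and in $\bbP^4$. Here the general theorems of
Wittenberg \cite{Wi} and of Morgan and Skorobogatov \cite{MS} assume the
finiteness of Tate--Shafarevich groups, and those of \cite{Wi} also assume
Schinzel's hypothesis. Colliot-Th\'el\`ene and Skorobogatov \cite{CTSk26} treat
unconditionally some special families of surfaces of Picard rank $1$ over $\bbQ$.

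We reach both remaining dimensions, over every number field, outside a small
exceptional set. Let $\cO$ be the ring of integers of $k$. The \emph{size} $|z|$
of a vector $z$ over $k$ is the largest Euclidean norm of a conjugate of $z$.
The following statement is Theorem \ref{main} below.

\begin{theorem*}
Let $k$ be a number field and let $n\geqslant4$. There is $\delta>0$ such that
the following holds for the pairs $(F,G)$ of quadratic forms over $\cO$ in $n+1$
variables whose vector of coefficients has size at most $A$.
\begin{itemize}
\item[(i)] All but a proportion $O(A^{-\delta})$ of them define a smooth complete
intersection which satisfies the Hasse principle and weak approximation.
\item[(ii)] The proportion having a nontrivial zero over $k$ is
$\rho+O(A^{-\delta})$, where $\rho>0$ is the product of the probabilities of
local solubility.
\item[(iii)] Let $1\leqslant K\leqslant A$. For all but a proportion
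$O(K^{-\delta})$ of the everywhere locally soluble pairs, a smallest nonzero
solution $x\in\cO^{n+1}$ exists and satisfies
\[
K^{-1}A^{2/(n-3)}\leqslant |x|\leqslant KA^{2/(n-3)}.
\]
\end{itemize}
\end{theorem*}

The range $n\geqslant4$ is optimal: over $\bbQ$, a positive proportion of the
intersections in $\bbP^3$ violate the Hasse principle \cite{Bh}. For $n=4$ an
exceptional set is unavoidable \cite{BSD}. The theorem does not prove the
conjecture stated above, since it does not describe the exceptional set. In
particular we do not show that, for $n=5$, this set contains no smooth variety.

The argument is the same for all Fano complete intersections of dimension at
least $2$, and we prove the existence of points in that generality (Theorem
\ref{general}). For hypersurfaces the question goes back to Poonen and Voloch
\cite{PV}. Browning, Le Boudec and Sawin \cite{BLS} answered it over $\bbQ$ with
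a logarithmic saving, leaving aside cubic surfaces. Theorem \ref{general} covers
cubic surfaces too. The existence of the density of locally soluble equations is
known \cite{PV,BBL}.

From \cite{BLS}, which was preceded by the work of Br\"udern and Dietmann
\cite{BD} on diagonal forms, we take the basic strategy. One computes the second
moment of the number of solutions of size $B$ by counting points in the lattice
of equations that vanish at two given vectors $x,y$. For this the lattice should
be spanned by vectors shorter than $A$. For two quadrics in $\bbP^4$ one has to
take $B$ larger than $A^2$, and the condition fails for many pairs.

We call a pair \emph{regular} if the condition holds with a small power to spare.
Regular pairs give the main term (Section 2). The \emph{irregular} pairs are
handled in two steps (Section 3). First, we count only solutions whose orthogonal
lattice is well balanced. In $\bbP^4$, products of linear forms then give
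spanning vectors of length about $B^{1/2}$, which narrowly fails to be enough.
Second, if this length cannot be improved, the linear forms satisfy one of a
short list of polynomial equations. This happens rarely (Proposition \ref{key}).
Finally, to save a power of $A$, we multiply the counting function by an
approximate inverse of the product of local densities, in the manner of Selberg's
mollifiers (Proposition \ref{mollifier}). The lower bound in (iii) is a first
moment estimate like that of Le Boudec \cite{LB}, and is proved in the appendix.

\subsection*{Conventions}
\begin{itemize}
\item $r=[k:\bbQ]$, $k_\infty=k\otimes\mathbb R$, $\hO=\prod_\fp\cO_\fp$, and
$\N\fa$ is the norm of an ideal $\fa$;
\item $\sigma$ runs over the $r$ embeddings $k\to\mathbb C$, $|z|_\sigma$ is the
Euclidean norm of $\sigma(z)$, and $|z|=\max_\sigma|z|_\sigma$; lattices in
$k_\infty^l$ are measured by the form $\sum_\sigma|z|_\sigma^2$;
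\item Haar measures are normalised so that $k_\infty/\cO$ and $\cO_\fp$ have
volume $1$;
\item a vector is \emph{primitive} if its coordinates generate the unit ideal;
\item $\|\varphi\|$ is the sum of the supremum norm and the Lipschitz constant of
$\varphi$;
\item $c$ and $C$ are a small and a large positive constant, which may change
from line to line. They and all implied constants depend only on $k$, $n$ and the
degrees of the equations.
\end{itemize}

\section{Preliminaries}

\subsection*{The family of equations}

Put $m=n+1$. Fix degrees $d_1,\dots,d_R\geqslant2$ with sum $d$, and assume
\begin{equation}\label{fano}
m\geqslant d+1,\qquad m\geqslant R+3.
\end{equation}
Let $V$ be the space of systems $f=(f_1,\dots,f_R)$ of forms of these degrees in
$X_1,\dots,X_m$, with the coefficients as coordinates. Put
\[
\nu=\dim V,\qquad \kappa=R/(m-d).
\]
For two quadrics, \eqref{fano} means $n\geqslant4$, and $\kappa=2/(n-3)$.

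The generic system defines a smooth complete intersection. By the
Nullstellensatz there are a nonzero polynomial $D\in\bbZ[V]$ and an integer $e$
such that, in $\bbZ[V][X_1,\dots,X_m]$,
\begin{equation}\label{null}
D(f)X_i^e\in\bigl(f_1,\dots,f_R,\ \text{the $R\times R$ minors of }
\partial f/\partial X\bigr)\qquad(1\leqslant i\leqslant m).
\end{equation}
We shall use the standard bounds for sublevel sets of a nonzero polynomial. The
set $\{f\in V(\cO_\fp):\fp^i\mid D(f)\}$ has measure $O(\N\fp^{-ci})$, uniformly
in $\fp$. The set $\{|f|\leqslant C:|D(f)|_\sigma\leqslant\varepsilon\}$ has
measure $O(\varepsilon^c)$. Both follow by induction on the number of variables
from the case of one variable.

\subsection*{Lattices and heights}

For a lattice $\Lambda$ of rank $l$, let $\lambda_1\leqslant\dots\leqslant\lambda_l$
be its successive minima, and put $\lambda(\Lambda)=\lambda_l$.

\begin{lemma}\label{lattice}
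With constants depending on $l$, the following hold.
\begin{itemize}
\item[(i)] $\Lambda$ has $O\bigl(\prod_i(A+\lambda_i)/\covol\Lambda\bigr)$ points
of length $O(A)$.
\item[(ii)] Let $\varphi$ be a Lipschitz function on $\Lambda\otimes\mathbb R$,
supported in a ball of radius $O(1)$. For $A\geqslant\lambda(\Lambda)$ and any
$z_0\in\Lambda\otimes\mathbb R$,
\[
\sum_{z\in z_0+\Lambda}\varphi(z/A)=\frac{A^l}{\covol\Lambda}
\Bigl(\int\varphi+O\bigl(\|\varphi\|\lambda(\Lambda)/A\bigr)\Bigr).
\]
\item[(iii)] There is a nonzero homomorphism $\Lambda\to\bbZ$ of norm
$O(1/\lambda(\Lambda))$.
\end{itemize}
\end{lemma}
\begin{proof}
For (i), use a reduced basis and Minkowski's second theorem. For (ii), tile the
space by fundamental domains of diameter $O(\lambda(\Lambda))$. Part (iii) is
Mahler's transference theorem. See \cite[Ch.~VIII]{Ca}.
\end{proof}

Throughout, $j\in\{1,2\}$ and $\bx$ denotes a $j$-tuple of vectors with $m$
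coordinates, so $\bx=x$ or $\bx=(x,y)$. Let $\fg=\fg(\bx)$ be the ideal generated
by its $j\times j$ minors. Put
\[
J(x)=\prod_\sigma|x|_\sigma,\qquad J(x,y)=\prod_\sigma|x\wedge y|_\sigma.
\]
The height of the subspace $\Pi\subset k^m$ with basis $\bx$ is
$H(\Pi)=H(\bx)=J(\bx)/\N\fg\geqslant1$.

\begin{theorem}[Schmidt {\cite[Theorems 1 and 3]{Sc}}]\label{schmidt}
The lattice $\Pi\cap\cO^m$ has covolume $\asymp H(\Pi)$. The number of subspaces
of $k^m$ of height at most $T$ is $O(T^m)$.
\end{theorem}

For a point $x\in\bbP^n(k)$, let $x^\perp$ be the lattice of linear forms over
$\cO$ vanishing at $x$.

\begin{lemma}\label{count}
Let $B,T,Y\geqslant1$.
\begin{itemize}
\item[(i)] There are $O(B^{j^2r}T^{m-j})$ independent $j$-tuples of vectors of
$\cO^m$ of size at most $B$ with $H(\bx)\leqslant T$.
\item[(ii)] There are $O(B^{r(m+1)}Y^{-r(m-1)})$ points $x\in\bbP^n(k)$ with
$H(x)\leqslant B^r$ and $\lambda(x^\perp)\geqslant Y$.
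\end{itemize}
\end{lemma}
\begin{proof}
If a subspace $\Pi$ of dimension $j$ is spanned by integral vectors of size
$O(B)$, then $\lambda(\Pi\cap\cO^m)\ll B$. So it contains $O(B^{jr}/H(\Pi))$ such
vectors. Summing the $j$-th power of this bound over dyadic ranges of $H(\Pi)$
gives (i).

For (ii), represent the point by $x\in\cO^m$ with $|x|\ll B$. This is possible by
the finiteness of the class number and the unit theorem. Lemma \ref{lattice}(iii)
gives a nonzero homomorphism $x^\perp\to\bbZ$ of norm $O(1/Y)$. It extends to all
linear forms over $\cO$. After multiplication by the discriminant of $k$, it has
the form $u\mapsto\Tr u(z)$ with $z\in\cO^m\setminus kx$. The bound on its norm
says that $z$ is at distance $O(1/Y)$ from $k_\infty x$. Subtracting an element
of $\cO x$, we may assume $|z|\ll B$. Thus $x$ lies in a plane of height
$O((B/Y)^r)$ spanned by integral vectors of size $O(B)$. A dyadic sum as above
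shows that these planes contain $O(B^{2r}(B/Y)^{r(m-1)})$ such vectors.
\end{proof}

\begin{lemma}\label{equi}
Let $\N\fn\leqslant L$ and $\chi\colon(\cO/\fn)^{jm}\to[0,1]$. Let $W$ be a
function on $k_\infty^{jm}$, supported in a fixed ball, with $\|W\|\leqslant L$.
Let $\mathcal G\subset\hO^{jm}$ be the set of tuples of rank $j$ modulo every
prime not dividing $\fn$. Then
\[
B^{-jmr}\sum_{\bx\in\cO^{jm}\cap\mathcal G}\chi(\bx)W(\bx/B)
=\int W\int_{\mathcal G}\chi+O(L^CB^{-c}).
\]
\end{lemma}
\begin{proof}
On independent tuples, $\one_{\mathcal G}$ is the sum of the M\"obius function
over the divisors $\fd$ of $\fg$ prime to $\fn$. Keep only the terms with
$\N\fd\leqslant Z$. The error is $O_\varepsilon(B^\varepsilon)$, and it occurs
only if $\N\fg>Z$. By Lemma \ref{count}(i), this affects $O(B^{jmr}Z^{-2})$
tuples. On the $O(B^{jmr-r})$ dependent tuples the truncated sum is $O(Z)$.

Each remaining term is periodic modulo $\fn\fd$. Lemma \ref{lattice} replaces
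the normalised sums by integrals, with total error $O((LZ)^C/B)$. For squarefree
$\fd$, the condition $\fd\mid\fg$ has measure
$O_\varepsilon(\N\fd^{-(m-j+1)+\varepsilon})=O(\N\fd^{-2})$. So completing the
sum over $\fd$ costs $O(L/Z)$. Take for $Z$ a small power of $B$.
\end{proof}

\subsection*{The local densities}

Let $e_\bx\colon V\to\mathbb A^{jR}$ be evaluation at $\bx$. The \emph{shell} is
the set of $x\in k_\infty^m$ with $1/2\leqslant|x|_\sigma\leqslant1$ for all
$\sigma$.

\begin{lemma}\label{evaluation}
\begin{itemize}
\item[(i)] Let $\bx$ be a tuple of primitive vectors over $\cO$, $\cO_\fp$ or
$\hO$, with $\fg$ of finite index. The image of $e_\bx$ has index $\N\fg^R$, and
its cokernel is killed by $\fg$. Consequently $\ker e_\bx$ and
$\{f:e_\bx(f)\equiv0\bmod\fq\fg\}$ have the same reduction modulo any ideal
$\fq$.
\item[(ii)] For an independent tuple in the shell, the real linear map
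$e_\bx\colon V(k_\infty)\to k_\infty^{jR}$ has Jacobian $\asymp J(\bx)^R$.
\end{itemize}
\end{lemma}
\begin{proof}
Work at one place and with one form $f_i$. After an integral, respectively
unitary, change of variables, $x$ lies on the first axis. This settles $j=1$. For
$j=2$, consider the values at $y$ of the monomials other than $X_1^{d_i}$. At a
finite place they generate $(y_2,\dots,y_m)=\fg$. At an infinite place they form
a vector of norm $\asymp|x\wedge y|_\sigma$.
\end{proof}

For a residue class $a\in V(\cO/\fq)$, let $\mu_\bx(a)$ be the proportion of
$\ker e_\bx$ which lies in $a$. Once $\fg$ is fixed, it depends only on $\bx$
modulo $\fq\fg$.

Let $E_\fp\subset V(\cO_\fp)$ be the set of systems with a primitive zero, and
let $\rho_\fp$ be its measure. Let $\tau_{\fp,i}(f)$ be $\N\fp^{iR}$ times the
probability that a primitive $x\in\cO_\fp^m$ satisfies $f(x)\equiv0\bmod\fp^i$.

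\begin{lemma}\label{finite}
\begin{itemize}
\item[(i)] The functions $\tau_{\fp,i}$ converge in $L^2$ to a function
$\tau_\fp$ whose mean on each class modulo $\fp^i$ is $\tau_{\fp,i}$. We have
$\int(\tau_\fp-1)^2\ll\N\fp^{-2}$, and $\tau=\prod_\fp\tau_\fp$ converges in
$L^2(V(\hO))$.
\item[(ii)] For every residue class $a$ and $j=1,2$,
\[
\int_a\tau^j=\mathbb E\bigl(\N\fg(\bx)^R\mu_\bx(a)\bigr),
\]
where the mean is over $j$-tuples of primitive vectors of $\hO^m$.
\item[(iii)] Outside a union of classes modulo $\fp^i$ of measure
$O(\N\fp^{-ci})$, we have $\tau_\fp=\tau_{\fp,i}$, and every system with a
primitive zero modulo $\fp^i$ lies in $E_\fp$. Up to a null set,
$E_\fp=\{\tau_\fp>0\}$.
\end{itemize}
\end{lemma}
\begin{proof}
Since $e_x$ is surjective, the functions
$\tau_\fn=\prod_{\fp^i\|\fn}\tau_{\fp,i}$ form a martingale of mean $1$.
Moreover,
\[
\int_a\tau_\fn^j=\mathbb E\Bigl(\N\fn^{jR}\,
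\mathrm{vol}\{f\in a:e_\bx(f)\equiv0\bmod\fn\}\Bigr).
\]
By Lemma \ref{evaluation}, the quantity in brackets is at most $\N\fg^R$, and it
equals $\N\fg^R\mu_\bx(a)$ when $\fq\fg\mid\fn$. For $j=2$, the probability that
$\fa\mid\fg$ is
\begin{equation}\label{probg}
1/\#\bbP^n(\cO/\fa)\leqslant\N\fa^{-(m-1)}\leqslant\N\fa^{-R-2}.
\end{equation}
Hence $\N\fg^R$ is integrable and $\int\tau_{\fp,i}^2=1+O(\N\fp^{-2})$. Parts
(i) and (ii) follow from martingale convergence and dominated convergence.

For (iii), suppose that $l=v_\fp(D(f))$ satisfies $2l+1\leqslant i$. This
excludes a union of classes of measure $O(\N\fp^{-ci})$. Let $x$ be a primitive
zero modulo $\fp^i$. By \eqref{null}, the matrix $f'(x)$ has a maximal minor of
valuation at most $l$. If $\pi$ is a uniformiser, we can therefore write
\[
f(x+\pi^{l+1}z)=f(x)+\pi^{l+1}f'(x)\bigl(z+\pi g(z)\bigr)
\]
with an integral polynomial map $g$. The map $z\mapsto z+\pi g(z)$ is a bijective
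isometry. So $f$ sends the uniform measure on $x+\fp^{l+1}\cO_\fp^m$ to the
uniform measure on a subgroup containing $\fp^i\cO_\fp^R$. Thus $f$ has a zero in
this ball, and $\tau_{\fp,i'}(f)=\tau_{\fp,i}(f)$ for all $i'\geqslant i$.
\end{proof}

By Chebyshev's inequality, $1-\rho_\fp\ll\N\fp^{-2}$. Also $\rho_\fp>0$, since
$\int\tau_\fp=1$. Hence $\rho_0=\prod_\fp\rho_\fp$ is positive.

We turn to the infinite places. Fix a smooth function
$w\colon k_\infty^m\to[0,1]$, supported in the shell and equal to $1$ near the
set where all $|x|_\sigma=3/4$. Put $w(x,y)=w(x)w(y)$. Using the Leray measures
on the zero sets, define
\[
\tau_\infty(f)=\int w(x)\,\delta_0(f(x))\,dx,\qquad
I_\varphi(\bx)=\int\varphi(f)\,\delta_0(e_\bx(f))\,df,
\]
where $\delta_0$ is the Dirac mass. These make sense when $D(f)$ is invertible,
respectively when $\bx$ is independent at every infinite place. By Fubini's
theorem,
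\begin{equation}\label{fubini}
\int w(\bx)I_\varphi(\bx)\,d\bx=\int\varphi\,\tau_\infty^j.
\end{equation}
For bounded $\varphi$ of compact support the integrals converge. Indeed
$I_\varphi\ll J^{-R}\sup|\varphi|$, and even $J^{-R-1}$ is integrable on tuples
in the shell, because $R+1<m-1$.

Let $E_\infty\subset V(k_\infty)$ be the set of systems with a nontrivial zero
at every infinite place.

\begin{lemma}\label{infinite}
Let $Q\geqslant2$. On the set where $|f|\leqslant2$ and
$|D(f)|_\sigma\geqslant1/Q$ for all $\sigma$, the function $\tau_\infty$ and its
gradient are $O(Q^C)$. On this set, $\tau_\infty$ vanishes outside $E_\infty$ and
is $\gg Q^{-C}$ on $E_\infty$.
\end{lemma}
\begin{proof}
At a zero of $f$ in the shell, \eqref{null} gives at each place a Jacobian minor
of size $\gg1/Q$. All derivatives of $f$ are bounded. On a ball of radius
$\asymp Q^{-C}$ around this zero, $f$ and $m-R$ of the coordinates therefore form
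a chart. The first two derivatives of its inverse, including those with respect
to the coefficients of $f$, are $O(Q^C)$. A partition of unity on $O(Q^C)$ such
balls gives the upper bounds. If $f\in E_\infty$, scale a zero so that all
$|x|_\sigma=3/4$. The ball around it contributes $\gg Q^{-C}$.
\end{proof}

\subsection*{An approximate inverse of the density}

Say that a function on $V(\hO)$ has \emph{level} $Q$ if it is a linear
combination, with coefficients $O(Q^C)$, of $O(Q^C)$ indicator functions of
classes modulo ideals of norm at most $Q$.

\begin{proposition}\label{mollifier}
For every $Q\geqslant2$ there are real functions $M$ and $S$ of level $Q$ such
that $S=1$ on $E=\prod_\fp E_\fp$, and each of
\[
\int M\tau,\qquad\int M^2\tau^2,\qquad\int S^2
\]
equals $\rho_0+O(Q^{-c})$.
\end{proposition}
\begin{proof}
For $i\geqslant1$ put
$\varepsilon_{\fp,i}=\min(\N\fp^{-2},\N\fp^{-c(i-1)})$, with $c$ as in Lemma
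\ref{finite}. For a small enough $\gamma>0$,
\begin{equation}\label{rankin}
\sum_\fp\sum_{i\geqslant1}\N\fp^{2\gamma i}\varepsilon_{\fp,i}<\infty.
\end{equation}

On a class $a$ modulo $\fp^i$, let $g_{\fp,i}$ have the value
$\int_a\tau_\fp\big/\int_a\tau_\fp^2$, or $0$ if both integrals vanish. A nonzero
value of $\tau_{\fp,i}$ is at least $\N\fp^{-im}$. So the Cauchy--Schwarz
inequality gives $0\leqslant g_{\fp,i}\leqslant\N\fp^{im}$. The function
$\tau_\fp g_{\fp,i}$ is the orthogonal projection of $\one_{E_\fp}$ onto the
space $\tau_\fp\cdot\{\text{functions modulo }\fp^i\}$. These spaces increase
with $i$, and
\[
\int(\one_{E_\fp}-\tau_\fp g_{\fp,i})^2\ll\varepsilon_{\fp,i+1}.
\]
Indeed the integral is at most $\int(1-\tau_\fp)^2$. Also, a class on which
$\tau_\fp$ is constant contributes nothing, and any other class contributes at
most its measure.

Put $\Delta_{\fp,0}=g_{\fp,0}$ and $\Delta_{\fp,i}=g_{\fp,i}-g_{\fp,i-1}$. The
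functions $\tau_\fp\Delta_{\fp,i}$ are orthogonal, with sum $\one_{E_\fp}$. Hence
\[
b_{\fp,i}:=\int(\tau_\fp\Delta_{\fp,i})^2=\int\tau_\fp\Delta_{\fp,i},\qquad
\sum_{i\geqslant0}b_{\fp,i}=\rho_\fp,\qquad
b_{\fp,i}\ll\varepsilon_{\fp,i}\quad(i\geqslant1).
\]
For an ideal $\fq$ put $\Delta_\fq=\prod_\fp\Delta_{\fp,v_\fp(\fq)}$ and
$b_\fq=\prod_\fp b_{\fp,v_\fp(\fq)}$. The constants
$\Delta_{\fp,0}=b_{\fp,0}$ are $1+O(\N\fp^{-2})$, so the products converge. The
function $\Delta_\fq$ is periodic modulo $\fq$ and bounded by $\N\fq^m$. Take
$M=\sum_{\N\fq\leqslant Q}\Delta_\fq$. By orthogonality,
\[
\int M\tau=\int M^2\tau^2=\sum_{\N\fq\leqslant Q}b_\fq=\rho_0+O(Q^{-\gamma}),
\]
since $\sum_\fq b_\fq=\rho_0$ and $\sum_\fq\N\fq^\gamma b_\fq<\infty$ by
\eqref{rankin}.

Let $s_{\fp,i}$ be the indicator function of the systems for which $i\geqslant1$
is the least integer such that there is no primitive zero modulo $\fp^i$. For
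fixed $\fp$ these functions have disjoint supports, and their sum is
$1-\one_{E_\fp}$. By Lemma \ref{finite}, $\int s_{\fp,i}\ll\varepsilon_{\fp,i}$.
Put
\[
S=\sum_{\N\fq\leqslant Q}\ \prod_{\fp^i\|\fq}(-s_{\fp,i}).
\]
Then $S=1$ on $E$. Almost everywhere the sum over all $\fq$ is finite and equals
$\one_E$. Therefore
\[
|S-\one_E|\leqslant Q^{-\gamma}\prod_\fp\Bigl(1+\sum_{i\geqslant1}
\N\fp^{\gamma i}s_{\fp,i}\Bigr).
\]
The product lies in $L^2$ by \eqref{rankin}, which gives the last estimate.
\end{proof}

\section{The regular case}

From now on $A$ is large, and
\[
\eta=\frac1{12rm^3\nu},\qquad 1\leqslant K\leqslant A^{\kappa\eta},\qquad
B=KA^\kappa.
\]
In particular $K\leqslant B^\eta$.

\begin{definition}
A tuple $\bx$ is \emph{admissible} if it consists of independent primitive
vectors $x\in\cO^m$ with $x/B$ in the shell. Let $\Lambda_\bx\subset V(\cO)$ be
the kernel of $e_\bx$. An admissible tuple is \emph{regular} if
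$\lambda(\Lambda_\bx)\leqslant AB^{-\eta}$, and \emph{irregular} otherwise.
\end{definition}

A point of $\bbP^n(k)$ has $O(1)$ admissible representatives, since two of them
differ by a unit of size at most $2$. For admissible $\bx$ put
\[
h(\bx)=B^{jr}/H(\bx)=\N\fg(\bx)/J(\bx/B)\geqslant1.
\]

\subsection*{The equations through a given tuple}

\begin{lemma}\label{tail}
For $t\geqslant1$, the sum of $h(\bx)^R$ over the admissible $j$-tuples with
$h(\bx)\geqslant t$ is $O(B^{jmr}/t)$. For $0<\theta\leqslant1$, its sum over any
set of $O(\theta B^{jmr})$ admissible tuples is $O(\theta^{1/(R+1)}B^{jmr})$.
\end{lemma}
\begin{proof}
By Lemma \ref{count}(i), there are $O(B^{jmr}t^{-(m-j)})$ tuples with
$h\geqslant t$. As $m-j\geqslant R+1$, a dyadic sum gives the first claim. For
the second, split the sum at $h=\theta^{-1/(R+1)}$.
\end{proof}

Let $1\leqslant L\leqslant B^\eta$. A \emph{test function of level $L$} is a
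function
\[
\Phi(f)=\varphi(f/A)\one_a(f)
\]
on $V(\cO)$, where $\varphi$ is supported in $|f|\leqslant1$ with
$\|\varphi\|\leqslant L$, and $a$ is a class modulo an ideal $\fq$ with
$\N\fq\leqslant L$. Put
\[
T(\bx)=A^{-r(\nu-jR)}B^{jrd}\sum_{f\in\Lambda_\bx}\Phi(f),\qquad
T_0(\bx)=\N\fg^R\,\mu_\bx(a)\,I_\varphi(\bx/B).
\]

\begin{lemma}\label{one}
For every admissible $\bx$,
\[
T_0(\bx)\ll Lh(\bx)^R,\qquad
T(\bx)\ll Lh(\bx)^R\bigl(1+\lambda(\Lambda_\bx)/A\bigr)^{r\nu}.
\]
If $\bx$ is regular, then $T(\bx)=T_0(\bx)+O(L^2B^{-\eta}h(\bx)^R)$.
\end{lemma}
\begin{proof}
The lattice $\Lambda_\bx$ has rank $r(\nu-jR)$. By Lemma \ref{evaluation}(i), its
covolume for the measure $\delta_0(e_\bx(f))\,df$ is $\N\fg^{-R}$. By Lemma
\ref{evaluation}(ii) and homogeneity, its Euclidean covolume is
$\asymp B^{jrd}h(\bx)^{-R}$. The two bounds follow, using Lemma \ref{lattice}(i)
for the second.

The set $\Lambda_\bx\cap a$ is empty if $\mu_\bx(a)=0$. Otherwise it is a coset
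of $\fq\Lambda_\bx$, which has index $1/\mu_\bx(a)$ in $\Lambda_\bx$. For regular
$\bx$ we have $\lambda(\fq\Lambda_\bx)\leqslant LAB^{-\eta}\leqslant A$, and Lemma
\ref{lattice}(ii) applies.
\end{proof}

\subsection*{The main term}

\begin{proposition}\label{regular}
Let $\mathcal R$ be a set of regular $j$-tuples which contains all but
$O(B^{jmr-\eta})$ of the admissible ones. For a test function of level $L$,
\[
\zeta_k(m)^jB^{-jmr}\sum_{\bx\in\mathcal R}w(\bx/B)T(\bx)
=\int\varphi\,\tau_\infty^j\int_a\tau^j+O(L^CB^{-c}).
\]
\end{proposition}
\begin{proof}
By Lemmas \ref{tail} and \ref{one}, we may replace $T$ by $T_0$ and then sum over
all admissible tuples. By \eqref{fubini} and Lemma \ref{finite}(ii), the desired
main term is
\begin{equation}\label{target}
\int w(\bx)I_\varphi(\bx)\,d\bx\ \cdot\
\mathbb E\bigl(\N\fg^R\mu_\bx(a)\bigr).
\end{equation}

Let $t\geqslant2$. Both in the sum and in \eqref{target}, impose
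$\N\fg\leqslant t$. Also multiply $w$ by a cutoff of Lipschitz norm $O(t)$, equal
to $0$ for $J\leqslant1/t$ and to $1$ for $J\geqslant2/t$. The tuples affected in
the sum have $h\geqslant t/2$, so the normalised sum changes by $O(L/t)$. The
expression \eqref{target} changes by $O(L/t)$ too, by \eqref{probg} and the
integrability of $J^{-R-1}$.

Where $J\geqslant1/t$, the kernel of $e_\bx$ and the inverse of its Jacobian vary
with derivatives $O(t^C)$. So the product $W$ of $wI_\varphi$ with the cutoff
satisfies $\|W\|\ll Lt^C$. Fix $\fa$ with $\N\fa\leqslant t$ and put
$\fn=(\fa\fq)^2$. At primes not dividing $\fn$, the conditions that the vectors
are primitive and that $\fg=\fa$ say exactly that $\bx$ has rank $j$ modulo the
prime. At the other primes these conditions, and the value of $\mu_\bx(a)$,
depend only on $\bx$ modulo $\fn$. Lemma \ref{equi} therefore applies to the
terms with $\fg=\fa$.

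The primitive vectors of $\hO^m$ have measure $1/\zeta_k(m)$. Summing over $\fa$,
we obtain \eqref{target} with an error $O(L/t+(Lt)^CB^{-c})$. Take for $t$ a
small power of $B$.
\end{proof}

\section{The irregular case}

\subsection*{Balanced vectors}

Put $Y=B^{1/(m-1)+\eta}$. An admissible vector $x$ is \emph{balanced} if
$\lambda(x^\perp)\leqslant Y$. An admissible pair is balanced if both its vectors
are. Since $2R\leqslant d\leqslant m-1$, we have $1/\kappa\geqslant2/(m-1)$. So
$A\geqslant B^{2(1-\eta)/(m-1)}$, and
\begin{equation}\label{critical}
Y^2\leqslant AB^{3\eta}.
\end{equation}
For two quadrics in $\bbP^4$ one has $1/\kappa=2/(m-1)$, and $Y^2$ is indeed
larger than $A$.

\begin{lemma}\label{balanced}
\begin{itemize}
\item[(i)] All but $O(B^{mr-\eta})$ admissible vectors are balanced. Every
balanced vector is regular.
\item[(ii)] Let $x,y\in k^m$ be independent. Let $u_1,\dots,u_{m-1}$ and
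$v_1,\dots,v_{m-1}$ be bases of the linear forms vanishing at $x$ and at $y$
respectively. In each degree at least $2$, the forms vanishing at $x$ and $y$ are
spanned by the products of the $u_iv_l$ with monomials.
\item[(iii)] For a balanced pair, $\lambda(\Lambda_{x,y})\ll Y^2$.
\end{itemize}
\end{lemma}
\begin{proof}
The first claim of (i) follows from Lemma \ref{count}(ii). The forms vanishing at
$x$ are spanned by monomial multiples of elements of $x^\perp$. So for balanced
$x$ we have $\lambda(\Lambda_x)\ll Y$, which is $o(AB^{-\eta})$ by
\eqref{critical}.

For (ii), take $x$ and $y$ as the first two basis vectors. In degree $e$, the
products then span the same space as the monomials other than $X_1^e$ and
$X_2^e$. For (iii), choose the $u_i$ and $v_l$ integral and of size at most $Y$.
\end{proof}

\subsection*{The number of irregular pairs}

The products $u_iv_l$ are linearly dependent. We use the relations among them to
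improve the bound $Y^2$ for almost all pairs.

\begin{proposition}\label{key}
There are $O(B^{2mr-1/(2m)})$ balanced irregular pairs.
\end{proposition}
\begin{proof}
Let $(x,y)$ be such a pair. Choose $u=(u_i)$ and $v=(v_l)$ as in Lemma
\ref{balanced}(ii), integral and of size at most $Y$. Let $\Lambda$ be the
lattice of quadratic forms over $\cO$ vanishing at $x$ and $y$. By that lemma and
\eqref{critical},
\[
\lambda(\Lambda)\gg\lambda(\Lambda_{x,y})>AB^{-\eta}\geqslant Y^2B^{-4\eta}.
\]
Lemma \ref{lattice}(iii) gives a nonzero homomorphism $\Lambda\to\bbZ$ of norm
$O(B^{4\eta}Y^{-2})$. Write it as $\Tr\circ\beta$, where $\beta$ is $\cO$-linear
with values in the inverse different. Put $\beta_{il}=\beta(u_iv_l)$. For
$\omega$ in a fixed $\bbZ$-basis of $\cO$, we have
$\Tr(\omega\beta_{il})\ll B^{4\eta}$. Hence there are only
$O(B^{4\eta r(m-1)^2})$ possible matrices $(\beta_{il})$. The matrix is nonzero,
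because the $u_iv_l$ span $\Lambda\otimes_\cO k$.

Now fix a nonzero matrix $(\beta_{il})$, and regard the $2m(m-1)$ coefficients of
$u$ and $v$ as variables. Let $P(u,v)$ be the matrix whose $(m-1)^2$ rows are the
coefficient vectors of the forms $u_iv_l$. When $(u,v)$ comes from an independent
pair, $P(u,v)$ has rank $q=m(m+1)/2-2$. Since $m\geqslant4$,
\begin{equation}\label{relations}
(m-1)^2-q=(m-2)(m-3)/2>0.
\end{equation}
Append $(\beta_{il})$ to $P(u,v)$ as one more column. For the $(u,v)$ found
above, this column lies in the span of the others. So all minors of order $q+1$
of the enlarged matrix vanish at $(u,v)$.

We claim that one of these minors is a nonzero polynomial. Suppose not, and fix
one $(u,v)$ coming from an independent pair. For all
$g,g'\in\mathrm{GL}_{m-1}(k)$, the matrix $(\beta_{il})$ lies in the column space
of $P(g^{-1}u,g'^{-1}v)$. Equivalently, $g\,(\beta_{il})\,{}^tg'$ lies in the
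column space of $P(u,v)$. As $(\beta_{il})\neq0$, these matrices span the space
of all square matrices of order $m-1$. This contradicts \eqref{relations}.

Thus $(u,v)$ lies on a hypersurface of bounded degree which depends only on
$(\beta_{il})$. Each coordinate ranges over a set of $O(Y^r)$ elements, so there
are $O(Y^{r(2m(m-1)-1)})$ possibilities for $(u,v)$. Each of them comes from
$O(1)$ admissible pairs. The total number of pairs is therefore
\[
\ll B^{4\eta r(m-1)^2}\,Y^{2rm(m-1)-r}
\leqslant B^{2mr+6rm^2\eta-1/m}\leqslant B^{2mr-1/(2m)}.\qedhere
\]
\end{proof}

\subsection*{The moments}

Define the normalised number of balanced solutions of $f\in V(\cO)$ by
\[
\cN(f)=\zeta_k(m)K^{-r(m-d)}
\sum_{\substack{x\text{ balanced}\\ f(x)=0}}w(x/B).
\]

\begin{proposition}\label{moments}
For a test function of level $L$ and for $j=0,1,2$,
\[
A^{-r\nu}\sum_{f\in V(\cO)}\Phi(f)\cN(f)^j
=\int\varphi\,\tau_\infty^j\int_a\tau^j+O(L^CK^{-c}).
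\]
\end{proposition}
\begin{proof}
For $j=0$ this follows from Lemma \ref{lattice}. For $j=1,2$, expand $\cN^j$ and
exchange the sums. Since $K^{m-d}A^R=B^{m-d}$, the independent tuples contribute
\[
\zeta_k(m)^jB^{-jmr}\sum_{\bx\text{ balanced}}w(\bx/B)T(\bx).
\]
By Lemma \ref{balanced}(i) and Proposition \ref{key}, Proposition \ref{regular}
applies to the set of balanced regular tuples. This gives the main term, and
finishes the case $j=1$.

Let $j=2$. For a balanced irregular pair, Lemma \ref{one}, Lemma
\ref{balanced}(iii) and \eqref{critical} give
$T(\bx)\ll LB^{3r\nu\eta}h(\bx)^R$. By Proposition \ref{key} and Lemma
\ref{tail}, these pairs contribute
\[
\ll LB^{3r\nu\eta-1/(2m(R+1))}\leqslant LB^{-1/(4m(R+1))}.
\]
Finally, each balanced $x$ is proportional to $O(1)$ balanced vectors, and
$T(x)\ll L$. So the dependent pairs contribute $O(LK^{-r(m-d)})$.
\end{proof}

\subsection*{The conclusion}

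Let $\rho_\infty>0$ be the relative measure of $E_\infty$ in the ball
$|f|\leqslant1$, and put $\rho=\rho_\infty\rho_0$.

\begin{theorem}\label{general}
Assume \eqref{fano}. There is $\delta>0$ with the following property. Let
$1\leqslant K\leqslant A$. Among the systems $f\in V(\cO)$ with
$|f|\leqslant A$, the proportion which are everywhere locally soluble, and the
proportion which have a zero $x\in\cO^m$ with $0<|x|\leqslant KA^\kappa$, are both
$\rho+O(K^{-\delta})$.
\end{theorem}
\begin{proof}
The second proportion increases with $K$ and is at most the first. After reducing
$\delta$, we may therefore assume $K\leqslant A^{\kappa\eta}$. We may also assume
that $K$ is large. Let $Q$ be a small power of $K$, to be fixed below.

Choose $\theta\colon V(k_\infty)\to[0,1]$ with $\|\theta\|\ll Q$ as follows. It
vanishes unless $|f|\leqslant1$ and all $|D(f)|_\sigma\geqslant2/Q$. It equals $1$
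if $|f|\leqslant1-1/Q$ and all $|D(f)|_\sigma\geqslant3/Q$. The part of the unit
ball where $\theta\neq1$ has measure $O(Q^{-c})$, and so has its neighbourhood of
radius $O(1/A)$. Hence only $O(A^{r\nu}Q^{-c})$ of our systems have
$\theta(f/A)\neq1$.

Put $\psi=\theta\one_{E_\infty}$. By Lemma \ref{infinite}, the functions $\psi$,
$\psi/\tau_\infty$ and $\psi/\tau_\infty^2$, extended by zero, have Lipschitz
norm $O(Q^C)$. Take $M$ and $S$ from Proposition \ref{mollifier}. For
$f\in V(\cO)$ with $\psi(f/A)>0$, put
\[
\xi(f)=M(f)\cN(f)/\tau_\infty(f/A).
\]
Then
\[
2\xi(f)-\xi(f)^2\ \leqslant\ \one_{\cN(f)>0}\ \leqslant\
\one_{f\text{ is everywhere locally soluble}}\ \leqslant\ S(f)^2.
\]
Multiply by $A^{-r\nu}\psi(f/A)$ and sum over $f$. The two outer sums are linear
combinations, with coefficients $O(Q^C)$, of $O(Q^C)$ sums as in Proposition
\ref{moments}, of level $O(Q^C)$. Up to $O(Q^CK^{-c})$, they equal
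\[
\int\psi\cdot\Bigl(2\int M\tau-\int M^2\tau^2\Bigr)
\qquad\text{and}\qquad\int\psi\cdot\int S^2.
\]
By Proposition \ref{mollifier}, both are $\rho_0\int\psi+O(Q^{-c})$. Moreover
$\int\psi$ is $\rho_\infty$ times the volume of the unit ball, up to $O(Q^{-c})$.

If $\cN(f)>0$, then $f$ has a nonzero integral zero of size at most
$B=KA^\kappa$. So both proportions in the theorem are
$\rho+O(Q^{-c}+Q^CK^{-c})$. It remains to take for $Q$ a small enough power of
$K$.
\end{proof}

\begin{theorem}\label{main}
Let $k$ be a number field and let $n\geqslant4$. Then assertions (i), (ii) and
(iii) of the introduction hold for pairs of quadratic forms in $n+1$ variables.
\end{theorem}
\begin{proof}
Apply Theorem \ref{general} with $R=2$ and $d_1=d_2=2$. With $K=A$ it gives (ii).
It also shows that only a proportion $O(A^{-\delta})$ of the pairs are everywhere
locally soluble without being soluble. With general $K$ it gives the upper bound
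in (iii), since $\rho>0$. The lower bound is Proposition \ref{lower}.

It remains to finish (i). The variety $X$ defined by $F=G=0$ is a smooth complete
intersection if $D(F,G)\neq0$, which excludes a proportion $O(A^{-r})$. Suppose
that $X$ is smooth and $X(k)\neq\varnothing$. For $n\geqslant5$, weak
approximation holds by \cite[Theorem 3.11]{CSS} and
\cite[Th\'eor\`eme 1]{CTSk92}. For $n=4$, the set $X(k)$ is dense in the
Brauer--Manin set \cite[Theorem 0.1]{SbSk}, and $\mathrm{Br}(X)=\mathrm{Br}(k)$
if $\det(F+tG)$ is an irreducible quintic \cite[Th\'eor\`eme 3.37]{Wi}. The
determinant of the generic symmetric matrix is irreducible, so $\det(F+tG)$ is
irreducible for generic $F$ and $G$. The pairs for which it is not an irreducible
quintic thus form a thin set. By Cohen's theorem \cite[\S13.1]{Se}, they make up
a proportion $O(A^{-r/2}\log A)$.
\end{proof}

\appendix
\section{Appendix}

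We show that for two quadrics the size $A^\kappa$ in Theorem \ref{general} cannot
be lowered. Here all solutions must be counted, whether balanced or not.

\begin{proposition}\label{lower}
Let $n\geqslant4$ and $K\geqslant1$. Among the pairs of quadratic forms over
$\cO$ of size at most $A$, the proportion with a zero $x\in\cO^{n+1}$ such that
$0<|x|\leqslant A^{2/(n-3)}/K$ is $O(K^{-r(n-3)})$.
\end{proposition}
\begin{proof}
Such a zero defines a point of height $H(x)\asymp b^r$, where $b$ is a power of
$2$ with $1\leqslant b\ll A^{2/(m-4)}/K\leqslant A^2$. The lattice $x^\perp$ has
covolume $\asymp b^r$, and the lattice $\Lambda$ of quadratic forms vanishing at
$x$ has covolume $\asymp b^{2r}$. Indeed, up to a constant, each covolume is the
Jacobian of evaluation at $x$ divided by the index of its image.

Since $x^\perp$ is an $\cO$-module, its successive minima fall into $m-1$ groups
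of $r$ comparable numbers. So there are $k$-independent forms
$u_1,\dots,u_{m-1}\in x^\perp$ with
\[
1\ll|u_1|\leqslant\dots\leqslant|u_{m-1}|\asymp\lambda(x^\perp),\qquad
\prod_i|u_i|\asymp b.
\]
In particular $|u_{m-2}|\ll b^{1/2}\ll A$ and $\lambda(x^\perp)\ll b$. The
products $u_iX_l$ span $\Lambda\otimes_\cO k$. Those with $i\leqslant m-2$ span
the quadrics containing a line, a subspace of codimension $2$. Hence all but $2r$
of the successive minima of $\Lambda$ are $O(A)$, and the others are
$O(\lambda(x^\perp))$. By Lemma \ref{lattice}(i), the proportion of pairs
vanishing at $x$ is
\[
\ll A^{-2r}b^{-4r}\bigl(1+\lambda(x^\perp)/A\bigr)^{4r}.
\]

Sum the last factor over the points of height $\asymp b^r$, using Theorem
\ref{schmidt} and Lemma \ref{count}(ii). With $\lambda$ running over powers of
$2$, the result is
\[
\ll b^{mr}+\sum_{A\leqslant\lambda\ll b}(\lambda/A)^{4r}\,b^{r(m+1)}\lambda^{-r(m-1)}
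\ll b^{mr}\bigl(1+(b/A^4)^r\log2A\bigr)\ll b^{mr},
\]
because $m-1\geqslant4$. These points thus account for a proportion
$O(A^{-2r}b^{r(m-4)})$ of the pairs. Summing over $b$ gives $O(K^{-r(m-4)})$.
\end{proof}

\begin{thebibliography}{CTSk26}
\small

\bibitem[Bh]{Bh} M. Bhargava, A positive proportion of plane cubics fail the Hasse
principle, arXiv:1402.1131 (2014).

\bibitem[BSD]{BSD} B. J. Birch, H. P. F. Swinnerton-Dyer, The Hasse problem for
rational surfaces, J. reine angew. Math. 274/275 (1975), 164--174.

\bibitem[BBL]{BBL} M. Bright, T. D. Browning, D. Loughran, Failures of weak
approximation in families, Compos. Math. 152 (2016), 1435--1475.

\bibitem[BLS]{BLS} T. D. Browning, P. Le Boudec, W. Sawin, The Hasse principle for
random Fano hypersurfaces, Ann. of Math. 197 (2023), 1115--1203.

\bibitem[BD]{BD} J. Br\"udern, R. Dietmann, Random Diophantine equations, I, Adv.
Math. 256 (2014), 18--45.

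\bibitem[Ca]{Ca} J. W. S. Cassels, An Introduction to the Geometry of Numbers,
Springer, 1959.

\bibitem[CT]{CT} J.-L. Colliot-Th\'el\`ene, Retour sur l'arithm\'etique des
intersections de deux quadriques, arXiv:2208.04121 (2022).

\bibitem[CSS]{CSS} J.-L. Colliot-Th\'el\`ene, J.-J. Sansuc, P. Swinnerton-Dyer,
Intersections of two quadrics and Ch\^atelet surfaces, I, J. reine angew. Math.
373 (1987), 37--107; II, 374 (1987), 72--168.

\bibitem[CTSk92]{CTSk92} J.-L. Colliot-Th\'el\`ene, A. N. Skorobogatov,
Approximation faible pour les intersections de deux quadriques en dimension 3,
C. R. Acad. Sci. Paris S\'er. I 314 (1992), 127--132.

\bibitem[CTSk26]{CTSk26} J.-L. Colliot-Th\'el\`ene, A. N. Skorobogatov, Hasse
principles from BSD for small Selmer corank, arXiv:2612.02859 (2026).

\bibitem[HB]{HB} D. R. Heath-Brown, Zeros of pairs of quadratic forms, J. reine
angew. Math. 739 (2018), 41--80.

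\bibitem[LB]{LB} P. Le Boudec, Height of rational points on random Fano
hypersurfaces, Algebra Number Theory 15 (2021).

\bibitem[Mo]{Mo} A. Molyakov, Le principe de Hasse pour les intersections de deux
quadriques dans $\bbP^7$, arXiv:2305.00313 (2023).

\bibitem[MS]{MS} A. Morgan, A. N. Skorobogatov, Hasse principle for intersections
of two quadrics via Kummer surfaces, arXiv:2407.16459 (2024).

\bibitem[PV]{PV} B. Poonen, J. F. Voloch, Random Diophantine equations, in
Arithmetic of Higher-Dimensional Algebraic Varieties, Progr. Math. 226,
Birkh\"auser, 2004, 175--184.

\bibitem[SbSk]{SbSk} P. Salberger, A. N. Skorobogatov, Weak approximation for
surfaces defined by two quadratic forms, Duke Math. J. 63 (1991), 517--536.

\bibitem[Sc]{Sc} W. M. Schmidt, On heights of algebraic subspaces and diophantine
approximations, Ann. of Math. 85 (1967), 430--472.

\bibitem[Se]{Se} J.-P. Serre, Lectures on the Mordell--Weil Theorem, Vieweg, 1989.

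\bibitem[We]{We} D. Wei, Intersections of two quadrics in $\mathbf P^5$ and
$\mathbf P^6$, arXiv:2612.12782 (2026).

\bibitem[Wi]{Wi} O. Wittenberg, Intersections de deux quadriques et pinceaux de
courbes de genre 1, Lecture Notes in Math. 1901, Springer, 2007.

\end{thebibliography}
\end{document}
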